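# Exact Critical Temperature of a Random-Bond Ising Model: the Case of Lattices with Threefold Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract**

The critical temperature of a planar Ising model is classically located by duality, which must be combined with the star-triangle move when the lattice is not self-dual. For quenched random couplings this move normally destroys independence, and on the triangular and honeycomb lattices only estimates and conjectures have been available. In this paper we determine such critical temperatures exactly. We consider the laws $\nu_\theta$ with density proportional to $(\sinh 2J)^{\theta-1}$, $0<\theta<1$, and show that they are the only laws with smooth positive densities for which the move preserves independence. We then prove that the critical inverse temperature equals $1$ on the triangular lattice with i.i.d. couplings of law $\nu_{1/3}$, and on the honeycomb lattice with i.i.d. couplings of law $\nu_{2/3}$. The same holds on the lattice of any periodic line arrangement with threefold symmetry, with $\theta$ read off from the angles between the lines. The disorder is not assumed to be weak. The proof combines an observable on the torus that is odd under duality with a sharp threshold estimate and a crossing argument in triangles.

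## 1. Introduction

The planar Ising model owes much of its exact solvability to two transformations. Duality exchanges high and low temperatures, and so locates the transition on the square lattice [1]. The star-triangle move turns the honeycomb lattice into the triangular one, and together with duality it gives the critical points of both [2]. Baxter extended this reasoning to lattices built from arrangements of lines [3], and the critical temperature is now known for every periodic planar ferromagnet [4, 5].

Much less is known when the couplings are random and frozen. The solution of McCoy and Wu [6] requires disorder that is constant along rows. For independent couplings, Fisch [7] and Kinzel and Domany [8] observed that a self-dual law on the square lattice should be critical. Chayes and Shtengel [9] proved that the magnetisation then vanishes and the susceptibility diverges, without excluding a whole critical phase. For weak disorder the scaling limit of the interface has recently been obtained [10], at a temperature defined implicitly as the threshold of magnetisation.

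On the triangular and honeycomb lattices even the prediction is missing, because the star-triangle move turns independent couplings into dependent ones. Replica arguments give accurate estimates and conjectures for these lattices [11–14]. To our knowledge, however, no exact critical temperature has been established there for any non-constant i.i.d. law, apart from laws on $\{0,\infty\}$, which describe bond percolation.

This raises the question whether some law of the couplings survives the move, and whether the transition can then be located rigorously. We answer both parts affirmatively. For

$$
\nu_\theta(dJ)=\frac{4}{B\!\left(\frac{\theta}{2},\frac{1-\theta}{2}\right)}\,(\sinh 2J)^{\theta-1}\,dJ ,\qquad J>0,\quad 0<\theta<1, \tag{1}
$$

we prove that $\beta_c=1$ on the triangular lattice with law $\nu_{1/3}$, on the honeycomb lattice with law $\nu_{2/3}$, and on an infinite family of further lattices (Proposition 7).

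Selecting disorder by asking that a local move preserve independence is an established idea. It was studied for Yang-Baxter maps by Sasada and Uozumi [15], and for the dimer model by Duits and Van Peski [16]. Power-weighted measures compatible with the Yang-Baxter equation also occur in the deformed amplitudes of Bargheer, Huang, Loebbert and Yamazaki [17]. These live on the orthogonal Grassmannian, whose positive part parametrises planar Ising models [18], and the identity in section 3.2 should be regarded as a positive real counterpart of theirs.

For the probabilistic part we follow the plan of Beffara and Duminil-Copin [19], who pass from crossings on a torus to the plane through a sharp threshold [20–22]. Their crossing estimate uses a Markov property that is lost on averaging over disorder. We replace it by a comparison of scales in the manner of Bollobás and Riordan [23] and Tassion [24]. The general crossing theorem of [25] is proved for the symmetries of the square, so we give a separate argument.

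The paper is organised as follows. Section 2 defines the model. Section 3 treats the star-triangle move with random couplings and the uniqueness of the laws (1). Section 4 derives a self-duality on the torus, section 5 converts it into crossing estimates, and section 6 identifies the critical temperature. Section 7 discusses the scope of the result. Three calculations are placed in appendices.

## 2. The Ising Model on a Line Arrangement

We start from a locally finite arrangement of straight lines in the plane, no three of them concurrent. We assume it invariant under two independent translations and under a rotation through $2\pi/3$. Its cells can be coloured black and white like a chessboard, and the rotation, having odd order, preserves the colours. Identifying the plane with $\mathbb C$ and rescaling, we may take the rotation to be multiplication by $\zeta=e^{2\pi i/3}$, and the colour-preserving translations to form the lattice $\Gamma=\mathbb Z+\mathbb Z\zeta$.

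The graph $G$ has a vertex at the centroid of each black cell. It has an edge through each crossing of two lines, drawn as two segments joining the two black cells that meet there. The white cells define the dual graph $G^*$ in the same way. For an edge $e$, let $\pi\theta_e$ be the angle of the white sectors at its crossing. The couplings $J_e$ are independent, with laws $\nu_{\theta_e}$, and $\mathbb E$ denotes the average over them.

The simplest case is the kagome arrangement. With black hexagons, $G$ is the triangular lattice and every $\theta_e$ equals $1/3$. With black triangles, $G$ is the honeycomb lattice and every $\theta_e$ equals $2/3$.

The spins $\sigma_x=\pm1$ have Boltzmann weight $\exp(\beta\sum_{e=xy}J_e\sigma_x\sigma_y)$. We write $\langle\sigma_x\rangle^+_{\beta,J}$ for the spontaneous magnetisation.

The dual coupling $J^*$ is defined by $\sinh2J\,\sinh2J^*=1$. Since $|dJ|=|dJ^*|/\sinh 2J^*$, we have

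$$
J\sim\nu_\theta\quad\Longleftrightarrow\quad J^*\sim\nu_{1-\theta}. \tag{2}
$$

Duality therefore gives the model of the same arrangement with the colours exchanged.

We shall use the random-cluster representation, in which a set $\omega$ of open edges with $k(\omega)$ clusters has weight

$$
2^{k(\omega)}\prod_{e\in\omega}v_e,\qquad v_e=e^{2\beta J_e}-1 .
$$

The dual configuration $\omega^*$ consists of the edges of $G^*$ that cross closed edges. The following facts are standard [26].

- The measure is positively associated, also after conditioning on the states of some edges. It increases stochastically with those states, with the couplings and with the wiring of the boundary.
- Given all other edges, $e$ is open with probability between $v_e/(v_e+2)$ and $v_e/(v_e+1)$.
- Let $D(z,R)$ be the closed disc, and let $\phi^1_R$ and $\phi^0_R$ be the wired and free measures on the edges contained in $D(0,R)$. As $R\to\infty$ they decrease to $\phi^1$ and increase to $\phi^0$ respectively, and $\langle\sigma_x\rangle^+_{\beta,J}=\phi^1(x\leftrightarrow\infty)$.

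Let $\phi_n$ be the measure on the torus graph $G_n=G/n\Gamma$, with independent couplings on its edges, and put $\mu_{n,\beta}=\mathbb E\,\phi_n$. This averaged measure is invariant under $\Gamma$ and $\zeta$. It is also positively associated, as noted in [9]: for increasing $A$ the probability $\phi_n(A)$ increases with the couplings, and Harris' inequality applies to them.

We lift configurations on the torus to the plane. Let $\mathcal O$ be the union of the vertices and open edges, and $\mathcal C$ its complement, which contains all dual-open paths. We call $\mathcal O$ and $\mathcal C$ the two *phases*.

## 3. The Star-Triangle Move with Random Couplings

### 3.1 The elementary move

In this section and the next, $\beta=1$. Summing over the central spin of a star with couplings $L_1,L_2,L_3$ gives

$$
2\cosh(L_1\sigma_1+L_2\sigma_2+L_3\sigma_3)=\mathcal N\exp(K_1\sigma_2\sigma_3+K_2\sigma_3\sigma_1+K_3\sigma_1\sigma_2), \tag{3}
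$$

where $\mathcal N$ does not depend on the spins. Comparing the four values of the two sides, we find

$$
e^{4K_1}=\frac{\cosh 2L_1+\cosh(2L_2+2L_3)}{\cosh 2L_1+\cosh(2L_2-2L_3)} ,
$$

and cyclically. We put $a_i=2L_i$ and $b_i=2K_i^*$. We write $C_i,S_i$ for $\cosh a_i,\sinh a_i$, and $\tilde C_i,\tilde S_i$ for $\cosh b_i,\sinh b_i$. As $\tilde C_1=\coth2K_1$, the move becomes

$$
\tilde C_1=\frac{C_1+C_2C_3}{S_2S_3},\qquad\text{and cyclically.} \tag{4}
$$

This is the cosine law of a right-angled hyperbolic hexagon. In Appendix A we check that $a\mapsto b$ is an involution of $(0,\infty)^3$, and that

$$
\frac{\tilde S_1}{S_1}=\frac{\tilde S_2}{S_2}=\frac{\tilde S_3}{S_3}=:\kappa,\qquad 
\left|\det\frac{\partial b}{\partial a}\right|=\kappa , \tag{5}
$$

$$
db_1=\frac{\tilde S_1}{\kappa^2S_1S_2S_3}\,\big(da_1-\tilde C_3\,da_2-\tilde C_2\,da_3\big),\qquad\text{and cyclically.} \tag{6}
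$$

### 3.2 Invariance of the disorder

The same quantity $\kappa$ appears in (5) as a ratio and as a Jacobian. For any exponents $\theta_i$ we therefore have

$$
\prod_i \tilde S_i^{-\theta_i}\,db_i=\kappa^{\,1-\theta_1-\theta_2-\theta_3}\prod_i S_i^{-\theta_i}\,da_i . \tag{7}
$$

**Proposition 1.** *Let $\theta_1,\theta_2,\theta_3>0$ have sum $1$. The star couplings $L_i$ are independent with laws $\nu_{1-\theta_i}$ if and only if the triangle couplings $K_i$ are independent with laws $\nu_{\theta_i}$.*

*Proof.* By (7), the bijection $(L_i)\mapsto(K_i^*)$ preserves the product of the laws $\nu_{1-\theta_i}$. The claim follows from (2). ∎

Geometrically, let three lines bound a triangular cell with angles $\pi\theta_1,\pi\theta_2,\pi\theta_3$. If the cell is white, it is a triangular face of $G$ whose edges have parameters $\theta_i$. Pushing one line across the crossing of the other two replaces it by a black cell, which is the centre of a star with parameters $1-\theta_i$. So the move carries the random model of one arrangement to that of the other.

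### 3.3 Uniqueness

Suppose now that the $a_i$ are independent with positive $C^2$ densities $p_i$, and that the $b_i$ are independent too. By (5) their densities $\tilde p_i$ are positive and $C^2$, and $\prod p_i(a_i)=\kappa\prod\tilde p_i(b_i)$. Setting $F_i=\log p_i+\frac13\log S_i$ and $\tilde F_i=\log\tilde p_i+\frac13\log\tilde S_i$, we obtain

$$
\sum_iF_i(a_i)=\sum_i\tilde F_i(b_i).
$$

We regard $\Phi_i=S_iF_i'$ as a function of $C_i$, and $\Psi_i=\tilde S_i\tilde F_i'$ as a function of $\tilde C_i$. By (6), the coefficient of $da_1$ gives

$$
\tilde S_2\tilde S_3\,\Phi_1(C_1)=\Psi_1(\tilde C_1)-\tilde C_3\Psi_2(\tilde C_2)-\tilde C_2\Psi_3(\tilde C_3),\qquad 
C_1=\frac{\tilde C_1+\tilde C_2\tilde C_3}{\tilde S_2\tilde S_3}. \tag{8}
$$

Differentiating in $\tilde C_1$ yields $\Phi_1'(C_1)=\Psi_1'(\tilde C_1)$. For fixed $\tilde C_1$, the variable $C_1$ takes every value in $(1,\infty)$, so both sides are constant. By symmetry, $\Phi_i$ and $\Psi_i$ are affine with a common slope $\gamma_i$ for each $i$.

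We substitute this back into (8). The functions $1,\tilde C_2,\tilde C_3,\tilde C_2\tilde C_3,\tilde S_2\tilde S_3$ are linearly independent, so $\Phi_1=\gamma_1C_1$ and $\gamma_1+\gamma_2+\gamma_3=0$. Hence $p_i\propto S_i^{\gamma_i-1/3}$ for each $i$.

**Proposition 2.** *Among independent star couplings with positive $C^2$ densities, those of Proposition 1 are the only ones for which the triangle couplings are independent.*

*Proof.* Put $\theta_i=\frac13-\gamma_i$. These have sum $1$, and integrability of $p_i$ requires $0<\theta_i<1$. ∎

## 4. Reduction to the Torus

The move (3) preserves the law of the spins, but in general it changes the connections in the random-cluster representation. We therefore need a quantity that is defined by the spins and still detects long open paths.

### 4.1 An observable that is odd under duality

Each of the four classes $h\in H^1(\mathbb C/n\Gamma;\mathbb Z_2)$ can be represented by signs $h_e=\pm1$ on the edges of $G_n$. It defines a twisted partition function

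$$
Z_h=\sum_\sigma\prod_{e=xy}\big(1+v_e\mathbf 1[\sigma_x\sigma_y=h_e]\big),
$$

with $Z_0$ the untwisted one. On expanding the product, $Z_h$ becomes the total weight of those $\omega$ on whose cycles $h$ vanishes.

Let $\rho(\omega)\in\{0,1,2\}$ be the dimension of the span of these cycles in the mod 2 homology of the torus. Exactly $2^{2-\rho}$ classes vanish on them, so

$$
W(G_n,J):=\frac{1}{2Z_0}\sum_hZ_h=\phi_n\big[2^{1-\rho}\big]. \tag{9}
$$

On the torus we have $\rho(\omega^*)=2-\rho(\omega)$. Euler's formula reads $k(\omega^*)=k(\omega)+|\omega|-|V|+1-\rho(\omega)$, where $V$ is the vertex set. Since $v_ev_e^*=2$, the random-cluster measure $\phi_n^*$ of $(G_n^*,J^*)$ satisfies

$$
\phi_n^*(\omega^*)=\frac{2^{1-\rho(\omega)}\,\phi_n(\omega)}{W(G_n,J)} .
$$

Taking the mean of $2^{1-\rho(\omega^*)}=2^{\rho(\omega)-1}$ gives

$$
W(G_n^*,J^*)=W(G_n,J)^{-1}. \tag{10}
$$

On the other hand, $W$ is unchanged by a star-triangle move when $n$ is large. Indeed, each $h$ has a representative equal to $+1$ on the three edges involved, and then (3) multiplies all four $Z_h$ by the same factor.

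### 4.2 Sliding the lines

Choose one direction of the arrangement, and list the lines of that direction in order as $\ell_j$, $j\in\mathbb Z$. We translate every $\ell_j$ at constant speed until, at time $1$, it occupies the initial position of $\ell_{j+1}$. The other lines stay fixed. This motion is $\Gamma$-periodic, so it descends to the torus.

The graph changes only when a moving line passes through a crossing of two fixed lines. Each such passage is a star-triangle move, and simultaneous passages involve disjoint triples of edges. We update the couplings by (3) at each of these finitely many moves. Then $W$ stays constant, and by Proposition 1 the couplings remain independent with the laws prescribed by the angles.

At the end we recover the original arrangement. A generic point has been crossed by exactly one line, so the colours have been exchanged. By (2), $W(G_n,J)$ therefore has the same law as $W(G_n^*,J^*)$.

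**Proposition 3.** *For large $n$, each of the phases $\mathcal O$ and $\mathcal C$ has an unbounded component with $\mu_{n,1}$-probability at least $1/6$.*

*Proof.* By (10), $W$ and $1/W$ have the same law. Hence each of the events $W\le1$ and $W\ge1$ has probability at least $1/2$. Writing $r_j=\phi_n(\rho=j)$, equation (9) reads $W=1+r_0-r_2/2$.

If $W\le1$ then $r_0\le1/3$, and if $W\ge1$ then $r_2\le2/3$. Thus $\mu_{n,1}(\rho\ge1)\ge1/3$ and $\mu_{n,1}(\rho\le1)\ge1/6$. In the first case $\omega$ has a non-contractible cycle, and in the second $\omega^*$ has one. ∎

## 5. Circuits on the Torus

From now on $\beta\in[\frac12,2]$. Positive constants $c,C$ depend only on the arrangement, unless a subscript indicates otherwise.

### 5.1 Sharp threshold

The averaged measure need not be monotonic in the sense of [21]. It is, however, the image of a product measure under an increasing map, and this is enough for the usual threshold estimate.

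**Proposition 4.** *There is $c_0>0$ such that, for every increasing $\Gamma$-invariant event $A$ on $G_n$, the function $f(\beta)=\mu_{n,\beta}(A)$ satisfies*

$$
f'\ge c_0\,f(1-f)\log n .
$$

The proof is given in Appendix B.

### 5.2 Building a circuit from triangles

Fix $\beta$ and $\delta\in(0,1)$, take $n$ large, and write $\mu=\mu_{n,\beta}$. Let $H$ be the closed upper half-plane. For $s\in6\mathbb N$, let $\Delta_s$ be the closed equilateral triangle centred at $0$ with base $m_s+[-s/2,s/2]$, where $m_s=-is\sqrt3/6\in\Gamma$.

A *tripod* of the phase $X$ in $\Delta_s$ is a path-connected subset of $X\cap\Delta_s$ that meets all three sides. We need three facts.

1. A tripod has diameter greater than $s/4$. Indeed, the distances from any point of $\Delta_s$ to the three sides add up to $\sqrt3s/2$.
2. Any two tripods in $\Delta_s$ intersect. Indeed, a tripod cuts the triangle into pieces none of which meets all three sides.
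3. At least one phase has a tripod. Every two-colouring of the vertices of a triangulated triangle has a monochromatic connected subgraph meeting all three sides [27]. We apply this to a triangulation in which $\mathcal O\cap\Delta_s$ is a full subcomplex.

**Choice of two scales.** Put $N=2\lceil1/\delta\rceil+4$, and consider the sizes $6\cdot10^j\lfloor10^{-N-6}n\rfloor$ for $1\le j\le N$. By fact 3 there is a phase $X$ which, for at least $N/2$ of these sizes, has a tripod with probability at least $1/2$. We keep only those sizes. All events below concern this one phase and are monotone in the same direction, so they are positively correlated.

For an interval $I\subset\mathbb R$, let $Y_s(I)$ be the event that some tripod in $\Delta_s$ meets $m_s+I$. Let $p$ be the least integer, and $p'$ the greatest integer, such that

$$
\mu\big(Y_s((-\infty,p])\big)\ge\tfrac18,\qquad \mu\big(Y_s([p',\infty))\big)\ge\tfrac18 .
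$$

Put $w(s)=\max(1,p'-p)$. The extremal choice of $p$ and $p'$ gives

$$
\mu\big(Y_s([p-1,p'+1])\big)\ge\tfrac14 , \tag{11}
$$

and this interval has length at most $3w(s)$. Since $1\le w\le n$, the width $w$ cannot grow by a factor larger than $n^\delta$ at each of $\lceil1/\delta\rceil+1$ steps. We can therefore fix two retained sizes $s$ and $t$ with

$$
t\ge10s,\qquad w(t)\le n^\delta w(s).
$$

We write $w=w(s)$.

**Junctions.** For $z\in\Gamma$, let $\mathcal J$ be the following event. Some path-connected subset of $X\cap D(0,s)$ contains, for each $i=0,1,2$, a path in $\zeta^i(z+H)$ from $\zeta^i(z+(-\infty,0])$ to $\zeta^i(z+[w,\infty))$. We call these paths *arches*. We claim that $\mu(\mathcal J)\ge c$ for a suitable $z$ with $|z|\le s$.

If $p'>p$ at the size $s$, we take $z=m_s+p$. We intersect $Y_s((-\infty,p])$ and $Y_s([p',\infty))$ with their rotations by $\zeta$ and $\zeta^2$. By fact 2 the six tripods form a connected set, so $\mu(\mathcal J)\ge8^{-6}$.

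Otherwise $w=1$, and we take $z=0$. It then suffices that $X$ contain one fixed closed curve around the unit disc. This can be ensured by prescribing a bounded number of edges, which has probability at least $c$.

**Links.** At the size $t$, the interval in (11) is covered by at most $4n^\delta$ intervals $[q,q+w]$ with $q\in\mathbb Z$. One of them satisfies

$$
\mu\big(Y_t([q,q+w])\big)\ge n^{-\delta}/16 .
$$

Put $y=m_t+q$, and let $\mathcal L$ be the intersection of this event with its rotation by $\zeta$. Then $\mu(\mathcal L)\ge cn^{-2\delta}$. On $\mathcal L$, by fact 2, a path-connected subset of $X\cap\Delta_t$ meets both $y+[0,w]$ and $\zeta(y+[0,w])$. By fact 1 its diameter exceeds $2s$.

Put $u=y-z\in\Gamma$. The set just described lies in $y+H$ and contains a point of $y+[0,w]$. It is also too large to lie in $D(u,s)$. It must therefore meet the arch with $i=0$ of the translated junction $\mathcal J+u$. In the same way it meets the arch with $i=1$ of $\mathcal J+\zeta u$.

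A link thus joins two junctions that differ by the vector $d=(\zeta-1)u\in\Gamma$. From $t\sqrt3/6\le|y|\le t/\sqrt3+s$ and $|z|\le s\le t/10$ we get $|u|\le t$ and $t/4\le|d|\le2t$.

**Chains.** Let $M=\lceil200t/|d|\rceil\le800$. We intersect the junctions $\mathcal J+u+jd$ for $0\le j\le M$ with the links $\mathcal L+jd$ for $0\le j<M$. With probability at least $cn^{-1600\delta}$, the phase $X$ then contains a path from $D(u,s)$ to $D(u+Md,s)$. This path stays within distance $2t$ of the segment $[u,u+Md]$, whose length lies between $200t$ and $202t$.

Translate this event by an element of $\Gamma$ so that the midpoint of the segment is within distance $1$ of $20t\,i\,d/|d|$. Then intersect it with its two rotations. The three paths lie in strips of half-width $3t$ about the extended sides of an equilateral triangle of inradius $20t$. Each path crosses the other two strips completely, so the paths meet in pairs near the corners. They therefore contain a closed curve in $D(0,200t)$ that winds around $D(0,10t)$.

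**Proposition 5.** *For $\delta\in(0,1)$, all large $n$ and every $\beta\in[\frac12,2]$, there are a phase $X$ and a radius $r\in[c_\delta n,10^{-4}n]$ with the following property. With $\mu_{n,\beta}$-probability at least $cn^{-4800\delta}$, the phase $X$ contains a closed curve in $D(0,20r)$ winding around $D(0,r)$.*

*Proof.* Take $r=10t$ in the construction above. ∎

### 5.3 A dichotomy

Fix $\varepsilon\in(0,\frac14]$. Choose $\delta\in(0,1)$ with $4800\delta\le c_0\varepsilon/2$, and apply Proposition 5 at a value $\beta\in\{1-\varepsilon,1+\varepsilon\}$. Put $\beta'=\beta+\varepsilon$ if $X=\mathcal O$, and $\beta'=\beta-\varepsilon$ if $X=\mathcal C$.

Let $A$ be the union of all $\Gamma$-translates of the event in Proposition 5. We integrate Proposition 4 between $\beta$ and $\beta'$, applying it to the complement of $A$ if $X=\mathcal C$. For large $n$ this gives

$$
\mu_{n,\beta'}(A)\ge1-n^{-c_0\varepsilon/3}.
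$$

Choose points $z_1,\dots,z_m\in\Gamma$ that are $r/2$-dense in the torus, with $m\le C_\varepsilon$. Let $A_j$ be the event that $X$ contains a closed curve in $D(z_j,21r)$ winding around $D(z_j,r/2)$. Then $A\subset\bigcup_jA_j$, and all the $A_j$ have the same probability. Positive association gives

$$
\big(1-\mu_{n,\beta'}(A_j)\big)^m\le n^{-c_0\varepsilon/3}.
$$

Hence, for some $\gamma=\gamma(\varepsilon)>0$, all the $A_j$ occur together with probability at least $1-n^{-\gamma}$. When they do, every component of the *other* phase has diameter at most $42r\le n/100$.

**Proposition 6.** *For $\varepsilon\in(0,\frac14]$ there is $\gamma>0$ such that, for all large $n$,*

$$
\mu_{n,1+2\varepsilon}\big(\text{all components of }\mathcal C\text{ have diameter}\le n/100\big)\ge1-n^{-\gamma},
$$

$$
\mu_{n,1-2\varepsilon}\big(\text{all components of }\mathcal O\text{ have diameter}\le n/100\big)\ge1-n^{-\gamma}.
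$$

*Proof.* Take $\beta=1+\varepsilon$. If $X=\mathcal C$, then $\beta'=1$ and all components of $\mathcal O$ are bounded with probability at least $1-n^{-\gamma}$. This contradicts Proposition 3. So $X=\mathcal O$, which gives the first bound. The second follows in the same way from $\beta=1-\varepsilon$. ∎

## 6. The Critical Temperature

It remains to pass from the torus to the plane. Let $\beta=1+2\varepsilon$. For a large integer $R$ we define two increasing events.

- $A_R$: the disc $D(0,R)$ contains no dual-open path of diameter greater than $R/4$.
- $O_R$: the annulus $D(0,2R)\setminus D(0,R)$ contains an open circuit around the origin.

On the torus with $n=10R$, both are implied by the first event of Proposition 6. The disc $D(0,4R)$ embeds in this torus, and on its edges $\phi_n$ is dominated by $\phi^1_{4R}$. Therefore

$$
\mathbb E\,\phi^1_{4R}(A_R)\ge1-R^{-\gamma},\qquad \mathbb E\,\phi^1_{4R}(O_R)\ge1-R^{-\gamma}. \tag{12}
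$$

Now fix the couplings, and let $A$ be an increasing event depending only on edges that meet $D(0,R)$. On $O_R$, we condition on the outermost open circuit in the annulus and on the edges outside it. The measure inside is then wired on this circuit, so it dominates $\phi^1_{2R}$ there. Thus

$$
\phi^1_{4R}(A)\ge\phi^1_{4R}(O_R)\,\phi^1_{2R}(A).
$$

Applying this at the radii $2R,4R,\dots$ gives

$$
\phi^1(A_R)\ge\phi^1_{4R}(A_R)\prod_{j\ge1}\phi^1_{2^{j+2}R}\big(O_{2^jR}\big).
$$

By (12), it follows that

$$
\mathbb E\big[1-\phi^1(A_R)\big]\le C_\varepsilon R^{-\gamma}. \tag{13}
$$

For $\beta=1-2\varepsilon$ the same argument applies with open and dual-open paths exchanged, and with free measures in place of wired ones. It gives

$$
\mathbb E\,\phi^0\big(D(0,R)\text{ contains an open path of diameter}>R/4\big)\le C_\varepsilon R^{-\gamma}. \tag{14}
$$

**Proposition 7.** *Let $G$ be the graph of a periodic line arrangement with threefold symmetry, with independent couplings $J_e\sim\nu_{\theta_e}$. Almost surely, for every vertex $x$,*

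$$
\langle\sigma_x\rangle^+_{\beta,J}=0\quad\text{for all }\beta<1,\qquad \langle\sigma_x\rangle^+_{\beta,J}>0\quad\text{for all }\beta>1 .
$$

*In particular, $\beta_c=1$ on the triangular lattice with i.i.d. couplings of density proportional to $(\sinh2J)^{-2/3}$, and on the honeycomb lattice with i.i.d. couplings of density proportional to $(\sinh 2J)^{-1/3}$.*

*Proof.* Let $\beta=1+2\varepsilon$. By (13) and the Borel-Cantelli lemma, for almost every $J$ and $\phi^1$-almost surely, $A_{2^j}$ occurs for all large $j$. A dual circuit around the origin whose largest modulus lies in $(2^{j-1},2^j]$ violates $A_{2^j}$. So only finitely many dual circuits surround the origin, and there is an infinite open cluster. By positive association, every vertex belongs to an infinite cluster with positive probability.

Let $\beta=1-2\varepsilon$. By (14), for almost every $J$ the measure $\phi^0$ has no infinite cluster. In Appendix C we show that $\phi^0=\phi^1$ almost surely, for almost every $\beta\in[\frac12,1]$. The magnetisation therefore vanishes at values of $\beta$ arbitrarily close to $1$.

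Taking a sequence of values tending to $1$ on each side, and using monotonicity in $\beta$, completes the proof. ∎

We can also vary the law instead of the temperature. Let $\theta>\theta'$ and $\lambda=(1-\theta')/(1-\theta)>1$. The density of $\nu_\theta$, divided by that of $\lambda J$ with $J\sim\nu_{\theta'}$, has logarithmic derivative

$$
2(1-\theta)\big[\coth(2x/\lambda)-\coth2x\big]>0 .
$$

So $\nu_\theta$ stochastically dominates the law of $\lambda J$.

**Proposition 8.** *On the triangular lattice with i.i.d. couplings of law $\nu_\theta$, we have $\beta_c\le\frac32(1-\theta)$ for $\theta\ge\frac13$, and $\beta_c\ge\frac32(1-\theta)$ for $\theta\le\frac13$. At $\beta=1$ the transition therefore occurs exactly at $\theta=\frac13$.*

*Proof.* Compare with $\nu_{1/3}$ and apply Proposition 7. ∎

## 7. Discussion

We have determined the critical temperature of a quenched Ising ferromagnet with independent couplings on the triangular and honeycomb lattices, and on every lattice obtained from a periodic line arrangement with threefold symmetry. The self-duality behind this result holds only in law. A given sample is not self-dual, and its triangles do not satisfy the critical condition of the pure model.

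Several remarks on the scope of the result are in order.

First, it concerns one particular law on each lattice, up to a scaling of the couplings. Proposition 2 shows that this restriction is inherent in the method, since no other laws with smooth positive densities keep their independence under the move. The critical temperature for a general law, such as a binary one, remains open.

Second, the rotational symmetry is needed only in section 5.2. Propositions 3 and 4 hold for periodic arrangements without it. We therefore expect the anisotropic triangular lattice to be critical on the whole surface $\theta_1+\theta_2+\theta_3=1$, but we have proved this only at the symmetric point.

Third, we make no assertion about the magnetisation at $\beta=1$ itself, or about critical exponents. Since the temperature is now explicit and the disorder is of order one, these models may be a useful setting for such questions.

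## Appendix A. The Jacobian of the Move

Put $\mathcal D=C_1^2+C_2^2+C_3^2+2C_1C_2C_3-1>0$. From (4),

$$
\tilde S_1^2=\frac{(C_1+C_2C_3)^2-(C_2^2-1)(C_3^2-1)}{S_2^2S_3^2}=\frac{\mathcal D}{S_2^2S_3^2}.
$$

Hence $\tilde S_i/S_i=\kappa=\sqrt{\mathcal D}/(S_1S_2S_3)$ for each $i$. Similarly,

$$
\tilde C_1+\tilde C_2\tilde C_3=\frac{(C_1+C_2C_3)S_1^2+(C_2+C_1C_3)(C_3+C_1C_2)}{S_1^2S_2S_3}=\frac{C_1\mathcal D}{S_1^2S_2S_3}=C_1\tilde S_2\tilde S_3 ,
$$

so the map is an involution. Differentiating (4) gives

$$
\tilde S_1\,db_1=\frac{S_1}{S_2S_3}\big(da_1-\tilde C_3\,da_2-\tilde C_2\,da_3\big),
$$

which is (6).

The matrix with diagonal entries $1$ and off-diagonal entries $-\tilde C_i$ has determinant $-\tilde{\mathcal D}$, where $\tilde{\mathcal D}$ is $\mathcal D$ evaluated at $b$. Since the inverse move has ratio $1/\kappa$, we have $\sqrt{\tilde{\mathcal D}}=\tilde S_1\tilde S_2\tilde S_3/\kappa=\kappa^2S_1S_2S_3$. Therefore

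$$
\left|\det\frac{\partial b}{\partial a}\right|=\frac{\kappa^3S_1S_2S_3}{(\kappa^2S_1S_2S_3)^3}\,(\kappa^2S_1S_2S_3)^2=\kappa .
$$

## Appendix B. The Threshold Estimate

Let $I_e=\phi_n(A\mid\omega_e=1)-\phi_n(A\mid\omega_e=0)\ge0$. This quantity does not depend on $J_e$. Differentiating the weights, and using the bounds on the probability that $e$ is open, we find

$$
\partial_\beta\phi_n(A)=\sum_e\frac{2J_e(v_e+1)}{v_e}\,\phi_n(\omega_e=1)\,\phi_n(\omega_e=0)\,I_e\ \ge\ \sum_e\frac{2J_e}{v_e+2}\,I_e .
$$

Each term of the exact sum is at most $2J_e$, so we may differentiate under $\mathbb E$. Independence of $J_e$ and $I_e$ then gives

$$
f'\ge c\sum_e\mathbb E\,I_e . \tag{15}
$$

Following [21], we order the edges and sample them in turn from independent uniform variables $U_e$. The edge $e$ is opened when $U_e$ exceeds the conditional probability that it is closed, given $J$ and the earlier edges. The indicator of $A$ is then an increasing function of the independent variables $(J_e,U_e)_e$.

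The *influence* of a variable is the probability that this function is non-constant when that variable alone is varied. The theorem of [20] states that a Boolean function of $m$ independent variables, with mean $f$, has a variable of influence at least $c\,f(1-f)\,m^{-1}\log m$.

The influence of $J_e$ equals $\mathbb E\,I_e$, because the limits $J_e\to\infty$ and $J_e\to0$ produce the two conditional measures. The influence of $U_e$ is the mean of

$$
\phi_n(A\mid\eta,\ \omega_e=1)-\phi_n(A\mid\eta,\ \omega_e=0),
$$

where $\eta$ is the state of the earlier edges. Both terms increase with $\eta$. Conditioning on $\omega_e=1$ raises the law of $\eta$, and conditioning on $\omega_e=0$ lowers it. So this influence is at most $\mathbb E\,I_e$.

There are $Cn^2$ variables, and hence some edge has $\mathbb E\,I_e\ge c\,f(1-f)\,n^{-2}\log n$. Its $n^2$ translates have the same value of $\mathbb E\,I_e$. Inserting this in (15) proves Proposition 4.

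## Appendix C. Free and Wired Measures

Let $Z^1_R$ and $Z^0_R$ be the partition functions of $\phi^1_R$ and $\phi^0_R$. The two cluster counts differ by at most $CR$, so $|\log(Z^1_R/Z^0_R)|\le CR$ for all $\beta$ and $J$. Integrating the derivative in $\beta$ gives

$$
\sum_{e\subset D(0,R)}\int_{1/2}^1\mathbb E\Big[\partial_\beta\log v_e\,\big(\phi^1_R(\omega_e=1)-\phi^0_R(\omega_e=1)\big)\Big]\,d\beta\le CR .
$$

Each term is at least the corresponding term for $\phi^1$ and $\phi^0$, which is non-negative and $\Gamma$-periodic in $e$. Dividing by $R^2$ and letting $R\to\infty$ shows that the latter terms vanish.

Thus, for almost every $\beta\in[\frac12,1]$, the measures $\phi^0$ and $\phi^1$ almost surely have the same edge marginals. Since $\phi^1$ dominates $\phi^0$, they coincide.
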